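\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\med}{\mathrm{med}}

\begin{document}

\title[Random superpositions of Galilean boosts]
{Random superpositions of Galilean boosts and almost sure well-posedness
and scattering for the energy-critical NLS on $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cubic nonlinear Schr\"odinger equation on $\R^4$ with random data
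$\sum_j g_je^{i\xi_j\cdot x}f_j$, where the frequencies $\xi_j$ are arbitrary.
We prove almost sure local well-posedness under the critical condition
$\sum_j\|\nabla f_j\|_{L^2}^2<\infty$. It follows that a function in $H^s$,
$0\le s<1$, need only be randomized on frequency cubes of side $\jb{\xi}^s$, and
we show that this exponent is optimal. In the defocusing case we obtain almost
sure global existence and scattering at the same regularity, without smallness
or symmetry, for every function of finite variance and for a dense $G_\delta$
set of functions. For the Wiener randomization, this regularity is $L^2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
We consider the energy-critical cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=\pm|u|^2u,\qquad u|_{t=0}=u_0,\qquad (t,x)\in\R\times\R^4 .
\end{equation}
Two of its symmetries are the dilations and the Galilean boosts,
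\[
u\mapsto\lambda u(\lambda^2t,\lambda x),\qquad
u\mapsto e^{i\eta\cdot x-it|\eta|^2}u(t,x-2t\eta).
\]
Both preserve the $L^6_{t,x}$-norm, whereas only the first preserves the
$\dot H^1$-norm. The equation is locally well-posed in $\dot H^1$ \cite{CW} and
ill-posed at supercritical regularities \cite{CCT}. In the defocusing case (the
$+$ sign), finite energy solutions are global and scatter \cite{RV}.

Following Bourgain \cite{Bo} and Burq--Tzvetkov \cite{BT}, one can go below the
critical regularity by choosing the data at random. B\'enyi, Oh, and Pocovnicu
\cite{BOP1} multiplied the pieces of $\phi\in H^s(\R^4)$ on unit frequency cubes
by independent random variables. For this \emph{Wiener randomization} they proved
almost sure local well-posedness when $s>\frac35$; see also \cite{BOP2}. The range
was extended to $s>\frac13$ by Dodson, L\"uhrmann, and Mendelson \cite{DLM}, and
to $s>\frac14$ by Casteras, F\"oldes, and Uraltsev \cite{CFU}. For radial $\phi$,
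almost sure scattering was proved for $s>\frac56$ in \cite{KMV} and for
$s>\frac12$ in \cite{DLM}.

Further results are available for other randomizations. Spitz \cite{Sp}
randomizes the angular variable as well and obtains local solutions for
$s>\frac17$. After a further randomization in physical space, he obtains
scattering for $s>\frac57$. Shen, Soffer, and Wu \cite{SSW} prove scattering for
any $s$ by shrinking the cubes to side $\jb{\xi}^{-a}$ with $a=a(s)>10$. Burq,
Koch, Tzvetkov, and Visciglia \cite{BKTV} prove scattering for random Hermite
series of negative regularity.

In this paper we ask how \emph{little} randomization is needed at a given
regularity. The answer comes from a theorem that respects both symmetries above.
We then apply it to the large data problem.

\subsection{Randomization at variable scales}
Let $\{g_j\}_{j\ge1}$ be complex random variables on a probability space
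$(\Omega,\mathcal F,P)$. Our standing assumption is that
\begin{equation}\label{K}
\Big\|\sum_jc_jg_j\Big\|_{L^q(\Omega)}\le C\sqrt q\,\|c\|_{\ell^2}
\qquad\text{for all }q\ge2\text{ and }c\in\ell^2 .
\end{equation}
The independent sub-Gaussian variables of \cite{BOP1} satisfy \eqref{K}; see
\cite{BT}. We do not assume independence.

Let $0\le\alpha<1$. By an \emph{$\alpha$-decomposition} we mean a smooth
partition of unity $\{\psi_j\}$ on $\R^4$ such that
\[
|\psi_j|+|\nabla\psi_j|\le C,\qquad
\operatorname{supp}\psi_j\subset B(\xi_j,C\jb{\xi_j}^\alpha)
\]
for some points $\xi_j$, and such that each ball $B(\eta,\jb{\eta}^\alpha)$ meets
at most $C$ of the supports. Such partitions underlie Gr\"obner's
$\alpha$-modulation spaces \cite{Gr}. We set
\begin{equation}\label{rand}
\phi^\omega=\sum_jg_j(\omega)\psi_j(D)\phi,\qquad D=-i\nabla .
\end{equation}
The Wiener randomization is the case $\alpha=0$. In general, the shell
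$|\xi|\sim N$ carries about $N^{4(1-\alpha)}$ random variables.

More generally, let $\xi_j\in\R^4$ be arbitrary and let $f=\{f_j\}$ be a
sequence in $\dot H^1(\R^4)$. We consider
\begin{equation}\label{sup}
u_0^\omega=\sum_jg_j(\omega)e^{i\xi_j\cdot x}f_j,\qquad
\|f\|:=\Big(\sum_j\|\nabla f_j\|_{L^2}^2\Big)^{\frac12}<\infty .
\end{equation}
By \eqref{K} and Sobolev's inequality, the series converges in
$L^q(\Omega;L^4)$ for every finite $q$. The profiles $f_j$ may live at any scales
and may overlap in frequency. Taking $f_j=e^{-i\xi_j\cdot x}\psi_j(D)\phi$, we
see that \eqref{rand} is of this form, with
\begin{equation}\label{fphi}
\|f\|\lesssim\|\phi\|_{H^\alpha}.
\end{equation}

\subsection{Main results}
Write $S(t)=e^{it\Delta}$ and $\I F(t)=\int_0^tS(t-t')F(t')\,dt'$. A
\emph{solution} of \eqref{NLS} on an interval $I\ni0$ is a function
$u\in L^6(I\times\R^4)$ such that
\[
u=S(t)u_0\mp i\,\I(|u|^2u).
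\]
The last term lies in $C(I;L^2)$ because $|u|^2u\in L^2_{t,x}$. Solutions are
unique by Lemma \ref{LEM:L2} below.

\begin{theorem}\label{THM:1}
Let $u_0^\omega$ be as in \eqref{sup}, and take either sign in \eqref{NLS}.
\begin{itemize}
\item[(i)] Almost surely, there is $T_\omega>0$ such that \eqref{NLS} has a
solution on $[-T_\omega,T_\omega]$ with data $u_0^\omega$.
\item[(ii)] With probability at least $1-C\exp(-c\|f\|^{-2})$, it has a solution
on $\R$.
\end{itemize}
The constants $C,c>0$ depend only on the constant in \eqref{K}.
\end{theorem}

With a single profile, this is the deterministic theory in $\dot H^1$. For the
randomizations \eqref{rand}, it gives the exact threshold, including the endpoint.

\begin{theorem}\label{THM:2}
Fix $0\le\alpha<1$ and an $\alpha$-decomposition.
\begin{itemize}
\item[(i)] Let $\alpha\le s<1$ and $\phi\in H^s(\R^4)$. Almost surely,
\eqref{NLS} has a local solution with data $\phi^\omega$, and this solution is
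continuous with values in $H^s$. If $s>\alpha$, there is $\gamma>0$ such that,
for $0<T\le1$, it exists on $[-T,T]$ with probability at least
$1-C\exp(-cT^{-\gamma}\|\phi\|_{H^s}^{-2})$.
\item[(ii)] Suppose also that the $g_j$ are independent, with mean zero and
variance one. Then there is $\phi\in\bigcap_{s<\alpha}H^s(\R^4)$ such that,
almost surely, \eqref{NLS} has no solution with data $\phi^\omega$ on any
interval $[0,T]$.
\end{itemize}
\end{theorem}

At the threshold $s=\frac35$ of \cite{BOP1}, for instance, $N^{8/5}$ random
variables per shell suffice in place of $N^4$. Our last result concerns large data.

\begin{theorem}\label{THM:3}
Consider the defocusing equation, and fix $0\le\alpha<1$ and an
$\alpha$-decomposition. There is a dense $G_\delta$ set
$\mathcal G\subset H^\alpha(\R^4)$ with the following property. Let
$\phi\in H^\alpha(\R^4)$ and assume that
\[
\textup{(a)}\ \ \phi\in\mathcal G\qquad\text{or}\qquad
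\textup{(b)}\ \ |x|\phi\in L^2(\R^4).
\]
Then, almost surely, \eqref{NLS} has a solution
$u\in C(\R;H^\alpha)\cap L^6(\R\times\R^4)$ with data $\phi^\omega$, and
$S(-t)u(t)$ converges in $H^\alpha$ as $t\to\pm\infty$.
\end{theorem}

In particular, the Wiener randomization of any compactly supported
$L^2$-function almost surely leads to a global solution that scatters.

Let us outline the proof of Theorem \ref{THM:1}. We write $u=z+v$ with
$z=S(t)u_0^\omega$. The remainder $v$ cannot be expected to lie in $H^1$: already
for $\alpha=0$, the cubic iterate is in general no smoother than $H^{3s}$ (see
\cite{CFU}). Instead, we write $v$ as a sum of frequency-localized pieces, each
measured at the $\dot H^1$-level \emph{in its own Galilean frame}. The pieces are
summed in $\ell^1$ within each scale and in $\ell^2$ across scales.

An interaction between frequencies at distance $K$ then costs a factor $K$. Two
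transversality estimates, each worth $K^{-1/2}$, recover this factor exactly, so
we cannot afford even a logarithm in $K$. We avoid such losses by dominating the
random waves by \emph{envelopes}, which are square sums of one-dimensional
traveling profiles. For envelopes, the transversality estimate is an identity.

\begin{remark}
Several tools are borrowed. The pairing of local smoothing with maximal function
estimates goes back to \cite{KPV,IK}. It was brought to this problem in
\cite{DLM} and refined in \cite{CFU}. Whitney decompositions of pairs of
frequencies are used as in \cite{TVV}, and our space for $v$ is related to the
scaling limits of modulation spaces in \cite{SW}. The use of conformal
transformations to trade decay for regularity is well known; see \cite{BC} and,
for random data, \cite{BTT,BKTV}. The Baire category argument is also classical;
see \cite{Ga} for a recent instance.
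\end{remark}

\begin{remark}
Theorem \ref{THM:1} does not require finite mass. It also applies to
$\phi\in H^s$ with $s<0$, randomized on cubes of side $\jb{\xi}^{s}$.
\end{remark}

\begin{remark}
We do not know whether Theorem \ref{THM:3} holds for every $\phi\in H^\alpha$.
What is missing is an a priori bound on $v$ in the absence of spatial decay.
\end{remark}

\section{Deterministic and probabilistic linear estimates}

The map $u(t)\mapsto\bar u(-t)$ preserves our hypotheses, so we only construct
solutions for $t\ge0$. Unless stated otherwise, $\|\cdot\|_p$ is the space-time
$L^p$-norm. We use the Strichartz estimates \cite{KT}
\begin{equation}\label{Str}
\begin{gathered}
\|S(t)\phi\|_3\lesssim\|\phi\|_{L^2},\qquad
\|S(t)\phi\|_6\lesssim\|\nabla\phi\|_{L^2},\\
\|\I F\|_3+\|\I F\|_{L^\infty_tL^2_x}\lesssim
\min\big(\|F\|_{3/2},\|F\|_{L^1_tL^2_x}\big).
\end{gathered}
\end{equation}

\begin{lemma}\label{LEM:L2}
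Let $u,\tilde u$ be solutions on $I$ with $L^6$-norms at most $\Lambda$ and
$u_0-\tilde u_0\in L^2$. Then
\begin{equation}\label{Lip}
\|u-\tilde u\|_{L^\infty_tL^2_x}+\|u-\tilde u\|_3\le C(\Lambda)\|u_0-\tilde u_0\|_{L^2}.
\end{equation}
If $u_0\in H^s$ with $0\le s<1$, then $u\in C(I;H^s)$. If moreover
$I=[0,\infty)$, then $S(-t)u(t)$ converges in $H^s$ as $t\to\infty$.
\end{lemma}

\begin{proof}
On bounded intervals the nonlinearities lie in $L^1_tL^2_x$, so the left side of
\eqref{Lip} is finite there. Their difference is bounded in $L^{3/2}$ by
$C(\|u\|_6^2+\|\tilde u\|_6^2)\|u-\tilde u\|_3$. Splitting $I$ into intervals on
which the $L^6$-norms are small gives \eqref{Lip}.

Taking $\tilde u=0$ gives $|u|^2u\in L^{3/2}$, and hence the remaining claims for
$s=0$. For $0<s<1$, take $\tilde u=u(\cdot,\cdot+h)$ and apply dominated
convergence in the formula
$\|\phi\|_{\dot H^s}^2=c_s\int\|\phi(\cdot+h)-\phi\|_{L^2}^2|h|^{-4-2s}dh$.
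\end{proof}

\subsection{Packets and envelopes}
Given a unit vector $e$, write $x=ye+x'$ with $x'\perp e$, and $u=u(t,y,x')$. An
\emph{envelope} is a function given in the form
\[
A(t,y)=\Big(\sum_ka_k(y-2t\nu_k)^2\Big)^{\frac12},\qquad
\|A\|_*:=\Big(\sum_k\|a_k\|_{L^2(\R)}^2\Big)^{\frac12}.
\]
We call the numbers $\nu_k$ its velocities. We say that $A$ is an
$L^r$-envelope for $u$ in the direction $e$ if
$\|u(t,y,\cdot)\|_{L^r_{x'}}\le A(t,y)$. If the velocities of $A$ are at distance
at least $\kappa$ from those of $A'$, a linear change of variables gives
\begin{equation}\label{cross}
\|AA'\|_{L^2_{t,y}(\R^2)}^2
=\sum_{k,l}\frac{\|a_k\|_{L^2}^2\|a'_l\|_{L^2}^2}{2|\nu_k-\nu'_l|}
\le\frac{\|A\|_*^2\|A'\|_*^2}{2\kappa}.
\end{equation}

We call $Q=\eta+[-M,M]^4$, $M\in2^\Z$, the cube of center $\eta$ and \emph{size}
$M$. A \emph{packet} on $Q$ is a function $v\in C([0,\infty);L^2)$ with spatial
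Fourier support in $Q$ for which
\[
\|v\|_{X(Q)}=M\|v\|_{L^\infty_tL^2_x}+M\|v\|_3
+M^{\frac14}\sup_{e}\|v(t,y+2t\,\eta\cdot e,x')\|_{L^2_yL^\infty_tL^4_{x'}}
\]
is finite. This norm is invariant under dilations and boosts, applied to $v$ and
$Q$ together. By Bernstein's inequality and interpolation,
\begin{equation}\label{Lp}
\|v\|_p\lesssim M^{1-\frac6p}\|v\|_{X(Q)},\qquad 3\le p\le\infty .
\end{equation}
By Bernstein's inequality in $x'$, for each $e$ and $r\ge4$ the packet has an
$L^r$-envelope $A$ with the single velocity $\eta\cdot e$ and
\begin{equation}\label{env}
\|A\|_*\lesssim M^{\frac12-\frac3r}\|v\|_{X(Q)} .
\end{equation}

\begin{lemma}\label{LEM:lin}
There is $C_0\ge1$ with the following property. Let $\phi\in L^2$ and
$F\in L^\infty_tL^2_x$ have spatial Fourier support in $Q=\eta+[-M,M]^4$.
\begin{itemize}
\item[(i)] We have $\|S(t)\phi\|_{X(Q)}\lesssim M\|\phi\|_{L^2}$. If
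$Q=[-1,1]^4$, then also
$\|S(t)\phi\|_{L^2_yL^{12}_tL^r_{x'}}\lesssim\|\phi\|_{L^2}$ for $r\ge4$. Here
$t$ may range over all of $\R$.
\item[(ii)] We have $\|\I F\|_{X(Q)}\lesssim M\|F\|_{3/2}$.
\item[(iii)] Suppose that $\|F(t,y,\cdot)\|_{L^2_{x'}}\le A(t,y)G(t,y)$ in some
direction $e$, where $A$ is an envelope whose velocities are at distance at least
$\kappa\ge C_0M$ from $\eta\cdot e$. Then
\[
\|\I F\|_{X(Q)}\lesssim M\kappa^{-\frac12}\|A\|_*\|G\|_{L^2_{t,y}} .
\]
\end{itemize}
\end{lemma}

\begin{proof}
By symmetry we may take $Q=[-1,1]^4$.

(i) Fix a direction and let $\Pi=\chi(D_y)\chi(|D_{x'}|)$, where
$\chi\in C_c^\infty(\R)$ is real and equal to $1$ on $[-2,2]$. For $k=1,2$, the
operator $S(t)\Pi^k$ is a tensor product. Its factor in $x'$ maps $L^{4/3}$ to
$L^4$ with norm $O(\jb{t}^{-3/4})$. Its factor in $y$ has a kernel that is
$O(\jb{t}^{-1/2})$, and $O(|y|^{-10})$ for $|y|\gg\jb{t}$. The product of these
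bounds is at most $C(1+|t|+|y|)^{-5/4}$, which lies in $L^1_yL^{p/2}_t$ for
$8<p\le\infty$. For such $p$, Young's inequality gives
\begin{equation}\label{TT}
\Big\|\int S(t-t')\Pi^kH(t')\,dt'\Big\|_{L^2_yL^p_tL^4_{x'}}
\lesssim\|H\|_{L^2_yL^{p'}_tL^{4/3}_{x'}},
\end{equation}
whether we integrate over $\R$ or over $t'>t$. Now (i) follows from the $TT^*$
argument, \eqref{Str}, and Bernstein's inequality.

(ii) Only the last term of the norm needs a proof, and we use the argument of
Christ and Kiselev \cite{CK}. Let $\|F\|_{3/2}=1$. By repeated bisection, split
$[0,\infty)$ into consecutive intervals $J_{n,1},\dots,J_{n,2^n}$, on each of
which $F$ has $L^{3/2}$-norm $2^{-2n/3}$. Then
\[
\I F(t)=\sum_{n\ge1}\sum_{k=1}^{2^{n-1}}\mathbf 1_{J_{n,2k}}(t)\,
S(t)\int_{J_{n,2k-1}}S(-t')F(t')\,dt' .
\]
The square of the $L^2_yL^\infty_tL^4_{x'}$-norm is subadditive on functions with
disjoint time supports. By (i) and \eqref{Str}, the $n$th term therefore has norm
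$O(2^{n/2-2n/3})$, which is summable.

(iii) We argue by duality. Let $H\in C_c^\infty((0,\infty)\times\R^4)$ have norm
one in $L^1_tL^2_x$, in $L^{3/2}$, or in $L^2_yL^1_tL^{4/3}_{x'}$ for some
direction, not necessarily $e$. Take $\Pi$ adapted to that direction, and put
\[
w(t)=\int_t^\infty S(t-t')\Pi H(t')\,dt' .
\]
Then $\iint\I F\,\bar H=\iint F\bar w$ and $\partial_tw=i\Delta w-\Pi H$. The
operator $\Pi$ is bounded on each of the three spaces. Hence \eqref{Str} or
\eqref{TT} gives
\begin{equation}\label{wbound}
\sup_t\|w(t)\|_{L^2}^2\le2\iint|w|\,|\Pi H|\lesssim1 .
\end{equation}

Now use the coordinates given by $e$. For $\nu,y_0\in\R$,
\[
\frac d{dt}\int_{y>y_0+2t\nu}|w|^2dx
=2\int_{y=y_0+2t\nu}\big(\operatorname{Im}(\bar w\partial_yw)-\nu|w|^2\big)dx'
-2\operatorname{Re}\int_{y>y_0+2t\nu}\bar w\,\Pi H\,dx .
\]
Let $\Lambda=\sup_{y_0}\int_0^\infty\!\int|w(t,y_0+2t\nu,x')|^2dx'dt$. This is
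finite, since $w$ has bounded frequency support and vanishes for large $t$. The
same quantity for $\partial_yw$ is $O(\Lambda)$, because $\partial_yw$ is the
convolution in $y$ of $w$ with a fixed Schwartz function. Integrating the
identity and using \eqref{wbound}, we get $|\nu|\Lambda\le C+C\Lambda$. Thus
$\Lambda\lesssim|\nu|^{-1}$ for $|\nu|\ge C_0$, if $C_0$ is large. Finally,
\[
\Big|\iint F\bar w\Big|\le\|G\|_{L^2_{t,y}}
\Big(\sum_k\iint a_k(y-2t\nu_k)^2|w|^2\,dx\,dt\Big)^{\frac12}
\lesssim\kappa^{-\frac12}\|A\|_*\|G\|_{L^2_{t,y}}.\qedhere
\]
\end{proof}

\subsection{Random waves}
Fix $\{g_j\}$ and $\{\xi_j\}$. The \emph{random wave} with profiles $f$ is
$z=S(t)u_0^\omega$, where $u_0^\omega$ is given by \eqref{sup}. By \eqref{K},
\eqref{Str}, and Minkowski's inequality,
\begin{equation}\label{z6}
\|z(0)\|_{L^q(\Omega;L^4_x)}+\|z\|_{L^q(\Omega;L^6_{t,x})}\lesssim\sqrt q\,\|f\| .
\end{equation}

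Let $\PP_\theta$ be the sharp Fourier projection onto a set $\theta$. For
$L\in2^\Z$, let $f_{j,L}$ be the projection of $f_j$ onto
$\{L/2<|\xi|_\infty\le L\}$. We call $z$ \emph{finite} if only finitely many
$f_{j,L}$ are nonzero. In that case we set
\begin{gather*}
z_{j,L}=S(t)(e^{i\xi_j\cdot x}f_{j,L}),\qquad z_L=\sum_jg_jz_{j,L},\\
\sigma_{L,\theta}=\Big(\sum_j|\PP_\theta z_{j,L}|^2\Big)^{\frac12},\qquad
\mu_L(\theta)=L^2\sum_j\|\PP_\theta z_{j,L}(0)\|_{L^2}^2 .
\end{gather*}
Each $\mu_L$ is a deterministic measure on frequency space, and
$\sum_L\mu_L(\R^4)\sim\|f\|^2$. By \eqref{K},
\begin{equation}\label{point}
\|\PP_\theta z_L(t,x)\|_{L^q(\Omega)}\lesssim\sqrt q\,\sigma_{L,\theta}(t,x).
\end{equation}

Each $\PP_\theta z_{j,L}$ is a free wave with frequencies in a cube of size $2L$
centered at a point of $\theta$. So Lemma \ref{LEM:lin}(i), \eqref{Lp}, and
\eqref{env} give, for $p\ge3$ and $r\ge4$,
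\begin{equation}\label{sigma}
\|\sigma_{L,\theta}\|_p\lesssim L^{1-\frac6p}\mu_L(\theta)^{\frac12},\qquad
\|A_{L,\theta}\|_*\lesssim L^{\frac12-\frac3r}\mu_L(\theta)^{\frac12}.
\end{equation}
Here $A_{L,\theta}$ is a deterministic $L^r$-envelope for $\sigma_{L,\theta}$, in
any prescribed direction $e$, with velocities in
$\theta\cdot e=\{\xi\cdot e:\xi\in\theta\}$.

Let $\D_N$ be the grid of dyadic cubes of side $N\in2^\Z$. The next lemma provides
an envelope for the random function itself, at a small cost.

\begin{lemma}\label{LEM:env}
Let $N\ge L$, $\theta\in\D_N$, $4\le r\le12$, and let $e$ be a unit vector. There
is a random variable $B$ such that $\PP_\theta z_L$ has an $L^r$-envelope $A$ with
velocities in $\theta\cdot e$ and $\|A\|_*\le B$, and
\[
\|B\|_{L^q(\Omega)}\lesssim\sqrt q\,\Big(\frac NL\Big)^{\frac1{16}}
L^{\frac12-\frac3r}\mu_L(\theta)^{\frac12},\qquad q\ge240 .
\]
\end{lemma}

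\begin{proof}
By symmetry, let $N=1$ and let $\theta$ be centered at the origin. Write
$\zeta=\PP_\theta z_L$, $\sigma=\sigma_{L,\theta}$, and
$h=|\zeta|^{20}\sigma^{-19}$, with $h=0$ where $\sigma=0$. The space-time Fourier
support of $\zeta$ lies in a fixed compact set. Hence $|\zeta|\le|\zeta|*k$ for a
fixed rapidly decreasing $k\ge0$ on $\R^{1+4}$. For every $\rho>0$ we have
$|\zeta|\le\rho\sigma+\rho^{-19}h$, and so
\[
|\zeta|\le\rho\,(\sigma*k)+\rho^{-19}(h*k).
\]

Put $k_1(t,y)=\int k\,dx'$. Then
$\|\sigma*k\|_{L^r_{x'}}\lesssim(A_{L,\theta}^2*k_1)^{1/2}$. The right side is an
envelope with the same velocities as $A_{L,\theta}$ and comparable norm. By
H\"older's inequality in $t$ and Young's inequality in $y$, the function
$\sup_t\|h*k\|_{L^r_{x'}}$ is an envelope with velocity $0$ and norm $O(H)$, where
$H=\|h\|_{L^2_yL^{12}_tL^r_{x'}}$. Optimizing in $\rho$ for each $\omega$, we may
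take
\[
B=C\|A_{L,\theta}\|_*^{\frac{19}{20}}H^{\frac1{20}}.
\]
Since $q/20\ge12$, Minkowski's inequality, \eqref{point}, and
Lemma \ref{LEM:lin}(i) give
\[
\|H\|_{L^{q/20}(\Omega)}\lesssim q^{10}\|\sigma\|_{L^2_yL^{12}_tL^r_{x'}}
\lesssim q^{10}L^{-1}\mu_L(\theta)^{\frac12}.
\]
The claim follows from \eqref{sigma}, because $L\le1$ and
$\frac1{20}(\frac32-\frac3r)\le\frac1{16}$.
\end{proof}

We will also use the square function estimate of Rubio de Francia and Journ\'e
\cite{RdF,Jo}, in the special case
\begin{equation}\label{RdF}
\Big\|\Big(\sum_{\theta\in\D_N}|\PP_\theta\phi|^2\Big)^{\frac12}\Big\|_{L^p(\R^4)}
\lesssim_p\|\phi\|_{L^p(\R^4)},\qquad2\le p<\infty .
\end{equation}

\section{Almost sure local well-posedness}

Let $Y$ be the space of sums $v=\sum_{M\in2^\Z}\sum_kv_{M,k}$, where $v_{M,k}$ is
a packet on a cube $Q_{M,k}$ of size $M$ and arbitrary center. Its norm is
\[
\|v\|_Y=\inf\|a\|_{\ell^2},\qquad a_M=\sum_k\|v_{M,k}\|_{X(Q_{M,k})},
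\]
the infimum being over all such representations. Expand $\|v\|_6^6$ and apply
\eqref{Lp}, with $p=\infty$ for the smallest size, $p=3$ for the largest, and
$p=6$ for the others. This gives
\[
\|v\|_6^6\lesssim\sum_{M_1\le\dots\le M_6}\frac{M_1}{M_6}\,a_{M_1}\cdots a_{M_6}
\lesssim\|a\|_{\ell^2}^6 .
\]
Thus the series converges in $L^6$, and $Y$ is a Banach space embedded in $L^6$.

For an interval $J\subset[0,\infty)$, set
\[
\N_J(u_1,u_2,u_3)=\I(\mathbf 1_Ju_1\bar u_2u_3),\qquad
[u]_{M,J}=\max_{p\in\{3,4,12\}}M^{\frac6p-1}\|u\|_{L^p(J\times\R^4)} .
\]
The local theory rests on the following multilinear estimates.

\begin{proposition}\label{PROP}
\textup{(i)} Uniformly in $J$,
\[
\|\N_J(v_1,v_2,v_3)\|_Y\lesssim\prod_{i=1}^3\|v_i\|_Y .
\]
If $v_i=\sum v_{M,k}$ as above, then $\|v_i\|_Y$ may be replaced by
$\big\|\sum_k[v_{M,k}]_{M,J}\big\|_{\ell^2_M}$.

\textup{(ii)} Let $k\in\{1,2,3\}$, and insert random waves with profiles
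$f^1,\dots,f^k$ in $k$ of the arguments of $\N_J$. The norm of the resulting map
$Y^{3-k}\to Y$ (an element of $Y$ if $k=3$) is bounded, for all $J$
simultaneously, by a random variable whose $L^q(\Omega)$-norm is at most
\[
Cq^{\frac k2}\|f^1\|\cdots\|f^k\|,\qquad q\ge240 .
\]
\end{proposition}

We deduce Theorems \ref{THM:1} and \ref{THM:2} first, and prove the proposition
afterwards. For $z\in L^6$, let $\ZZ_k(z,J)$ be the largest norm of the maps
obtained by inserting $z$ in $k$ arguments of $\N_J$. Put $\ZZ=\max_k\ZZ_k$.

\begin{proof}[Proof of Theorem \ref{THM:1}]
Let $z=S(t)u_0^\omega$ and $\Gamma v=\mp i\,\N_J(z+v,z+v,z+v)$. On the ball of
radius $\rho\le1$ in $Y$,
\[
\|\Gamma v\|_Y\lesssim\ZZ(z,J)+\rho^3,\qquad
\|\Gamma v-\Gamma v'\|_Y\lesssim\big(\ZZ(z,J)+\rho^2\big)\|v-v'\|_Y .
\]
So there is an absolute constant $\eps_0>0$ such that $\Gamma$ has a fixed point
whenever $\ZZ(z,J)\le\eps_0$. If $0\in J$, then $z+v$ is a solution on $J$.
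Part (ii) follows by taking $J=[0,\infty)$, applying Chebyshev's inequality to
Proposition \ref{PROP}(ii), and optimizing in $q$.

For (i), choose finite waves $z^{(n)}$ with $\|f-f^{(n)}\|\le2^{-n}$. By
multilinearity and Proposition \ref{PROP}(ii),
$\sup_J|\ZZ(z,J)-\ZZ(z^{(n)},J)|\to0$ almost surely. Each $z^{(n)}$ is a finite sum
of packets, so $\ZZ(z^{(n)},[0,T])\to0$ as $T\to0$ by Proposition \ref{PROP}(i).
Hence $\ZZ(z,[0,T])\to0$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:2}]
(i) The first assertion follows from Theorem \ref{THM:1}, \eqref{fphi}, and
Lemma \ref{LEM:L2}. Let $s>\alpha$. Split $\phi$ at the dyadic frequency
$N\sim T^{-1/48}$, and write $z=z_{\rm lo}+z_{\rm hi}$ accordingly. The profiles
of $z_{\rm hi}$ have norm $O(T^a\|\phi\|_{H^s})$, where $a=(s-\alpha)/48$. The
function $z_{\rm lo}$ is a packet of size $N$, and Bernstein's inequality gives
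\[
[z_{\rm lo}]_{N,[0,T]}\lesssim N^2T^{\frac1{12}}\|\phi^\omega\|_{L^2}
\lesssim T^{a}\|\phi^\omega\|_{L^2}.
\]
Apply Proposition \ref{PROP}(ii) to the terms containing $z_{\rm hi}$, and
Proposition \ref{PROP}(i) to the others. This yields
\[
\|\ZZ_k(z,[0,T])\|_{L^q(\Omega)}\lesssim T^a\big(\sqrt q\,\|\phi\|_{H^s}\big)^k .
\]
Chebyshev's inequality gives the claim with $\gamma=2a/3$.

(ii) Take $\chi$ with $\widehat\chi\in C_c^\infty(B(0,1))$ and $\|\chi\|_{L^2}=1$.
For $k\ge k_0$, with $k_0$ large, let $|\eta_k|=4^k$ and
$L_k=\jb{\eta_k}^\alpha$, and set
\[
\phi_k=e^{i\eta_k\cdot x}L_k\chi(L_kx),\qquad\chi_k=L_k^2\phi_k,\qquad
\phi=\sum_kk\,\phi_k .
\]
Since $\|\phi_k\|_{H^s}\sim4^{k(s-\alpha)}$, we have $\phi\in H^s$ for all
$s<\alpha$. Consider
\[
X_k=\langle\phi^\omega,\chi_k\rangle=k\sum_jg_j\langle\psi_j(D)\phi_k,\chi_k\rangle .
\]
The coefficients in the last sum add up to $1$, and only $O(1)$ of them are
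nonzero. Hence $\mathbb E|X_k|^2\gtrsim k^2$, and \eqref{K} with the
Paley--Zygmund inequality gives $P(|X_k|\ge ck)\ge c$. Different $X_k$ involve
disjoint sets of indices $j$, so they are independent. By the Borel--Cantelli
lemma, $\sup_k|X_k|=\infty$ almost surely.

Now suppose that $u$ is a solution on $[0,T]$, with $T\le1$. For
$0\le t\le TL_k^{-2}$ we have $\|S(t)\chi_k\|_{L^{6/5}}\lesssim L_k^{-1/3}$ and
$\|S(t)\chi_k\|_{L^2}=L_k$. Pairing the integral equation with $S(t)\chi_k$, we get
for almost every such $t$
\[
|X_k|\lesssim L_k^{-\frac13}\|u(t)\|_{L^6_x}+L_kt^{\frac12}\|u\|_6^3 .
\]
Averaging in $t$ gives $|X_k|\lesssim T^{-1/6}\|u\|_6+\|u\|_6^3$ for all $k$. This
can happen only on a null set.
\end{proof}

Before proving Proposition \ref{PROP}, we fix a Whitney decomposition. Let
$R\ge100C_0$ be an integer; implicit constants may depend on it. Denote the center
of a dyadic cube $\theta$ by $\eta_\theta$. For $\theta,\theta'\in\D_K$, write
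\begin{itemize}
\item $\theta\approx\theta'$ if $|\eta_\theta-\eta_{\theta'}|_\infty\le RK$;
\item $\theta\sim\theta'$ if $\theta\not\approx\theta'$ but their parents satisfy
$\approx$.
\end{itemize}
In the second case, $RK<|\eta_\theta-\eta_{\theta'}|_\infty\le3RK$. The relation
$\approx$ passes from cubes to their parents. Hence, for each $N$, the space
$\R^4\times\R^4$ is the disjoint union of the sets $\theta\times\theta'$ with
$\theta\approx\theta'$ in $\D_N$ or with $\theta\sim\theta'$ in $\D_K$, $K\ge N$.
A point $\eta$ in one of these relations stands for the cube of the same grid
that contains it.

Call a unit vector $e$ \emph{good} for $a\in\R^4$ if $|a\cdot e|\ge|a|/2$. Fix a
finite $\frac15$-net $E$ of the unit sphere. Any two vectors $a,b$ have a common
good direction in $E$: approximate the bisector of $a$ and $\pm b$, with the sign
chosen so that the angle is not obtuse. Note also that $\theta\cdot e$ lies within
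distance $K$ of $\eta_\theta\cdot e$ when $\theta\in\D_K$. With our choice of $R$,
this ensures the condition $\kappa\ge C_0M$ each time we use
Lemma \ref{LEM:lin}(iii) below.

\begin{proof}[Proof of Proposition \ref{PROP}]
It suffices to treat finite random waves and finite sums of packets. Indeed, by
multilinearity, the estimates then make the maps built from rapidly converging
truncations almost surely Cauchy, uniformly in $J$. Their limits are identified by
\eqref{z6} and the continuity of $\N_J$ from $(L^6)^3$ to $C([0,T];L^2)$ for
finite $T$. The cutoff $\mathbf 1_J$ preserves spatial Fourier supports and
pointwise bounds, so we suppress it.

\medskip\noindent
{\bf Reduction to fixed scales.}
Fix $N_1,N_2,N_3\in2^\Z$. Let the $i$th factor $u_i$ be one of the following:
\begin{itemize}
\item a packet $v_i$ of size $N_i$ and norm one;
\item the component $z_i$ of a random wave at scale $L=N_i$.
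\end{itemize}
In the second case we write $z_{i,\theta}=\PP_\theta z_i$, we denote the
associated objects by $\sigma_{i,\theta}$, $A_{i,\theta}$, $\mu_i$, and we put
$m_i=\mu_i(\R^4)^{1/2}$.

Order the scales as $N_{\min}\le N_{\med}\le N$, and let $\delta=N_{\min}/N$.
Assign to the corresponding factors, in this order, the exponents
\[
(p_i,r_i)=(12,12),\quad(4,6),\quad(3,4).
\]
Then $\sum1/p_i=\frac23$ and $\sum1/r_i=\frac12$. With
$\lambda_i=N_i^{1/2-3/r_i}$, we have
\begin{equation}\label{exp}
N\prod_iN_i^{1-\frac6{p_i}}=\Big(\frac{N_{\min}}{N_{\med}}\Big)^{\frac12},\qquad
\lambda_1\lambda_2\lambda_3=\delta^{\frac14}.
\end{equation}
Envelopes for the $i$th factor are always $L^{r_i}$-envelopes. For
$\theta\in\D_N$, let $B_{i,\theta}$ be the maximum over $e\in E$ of the random
variables of Lemma \ref{LEM:env}. Then
\begin{equation}\label{B}
B_i:=\Big(\sum_{\theta\in\D_N}B_{i,\theta}^2\Big)^{\frac12}\quad\text{satisfies}\quad
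\|B_i\|_{L^q(\Omega)}\lesssim\sqrt q\,\delta^{-\frac1{16}}\lambda_im_i .
\end{equation}

We will split $\N_J(u_1,u_2,u_3)$ into a near part and a far part with the
following properties.

\smallskip
(N) The near part is a sum of packets of size $CN$, for a fixed dyadic $C$. The
sum of their norms is
\[
\lesssim(N_{\min}/N_{\med})^{\frac12}\prod_i[u_i]_{N_i,J}.
\]
If all three factors are random, we instead bound the $L^q(\Omega)$-norm of this
sum, with $\sqrt q\,m_i$ in place of $[u_i]_{N_i,J}$.

\smallskip
(F) The far part has $Y$-norm at most $\delta^{1/8}Z$. The random variable $Z$
depends on the three scales, but not on $J$, the packets, or their centers. It
satisfies $\|Z\|_{L^q(\Omega)}\lesssim\prod(\sqrt q\,m_i)$, where the product is
over the random factors.

\smallskip
Let us check that this suffices. By Schur's test, nonnegative sequences obey
\[
\Big\|\sum_{\max N_i=N}\Big(\frac{N_{\min}}{N_{\med}}\Big)^{\frac12}
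a^1_{N_1}a^2_{N_2}a^3_{N_3}\Big\|_{\ell^2_N}\lesssim\prod_i\|a^i\|_{\ell^2}.
\]
This sums the near parts. Here we use \eqref{Lp} for packets, and the bound
$\|[z_L]_{L,[0,\infty)}\|_{L^q(\Omega;\ell^2_L)}\lesssim\sqrt q\|f\|$, which
follows from \eqref{point} and \eqref{sigma}. For three random factors we first
apply Minkowski's inequality.

For the far parts, note that $\sum\delta^{1/8}\lesssim1$ when any one of the three
scales is held fixed. If there are one or two random factors, let $a$ be the
product of the coefficients $a^i_{N_i}$ of the other factors, as in the definition
of $Y$. Then
\[
\sum_{N_1,N_2,N_3}\delta^{\frac18}aZ\le
\Big(\sum\delta^{\frac18}a^2\Big)^{\frac12}\Big(\sum\delta^{\frac18}Z^2\Big)^{\frac12}.
\]
The first factor is $O(\prod\|a^i\|_{\ell^2})$, and the second has the required
$L^q(\Omega)$-norm. For three random factors, we use
$\sum\delta^{1/8}m_1m_2m_3\lesssim\prod\|f^i\|$. It remains to prove (N) and (F).

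\medskip\noindent
{\bf Case (1):} three packets.

The product has frequencies in a cube of size $4N$. Lemma \ref{LEM:lin}(ii),
H\"older's inequality with the exponents $p_i$, and \eqref{exp} give (N). There is
no far part. This proves (i). All near terms below are estimated in the same way.

\medskip\noindent
{\bf Case (2):} three random factors.

Call a triple of cubes in $\D_K$ \emph{close} if $\theta_1\approx\theta_2$ and
$\theta_3\approx\theta_2$. The product is the sum of the functions
$F=z_{1,\theta_1}\bar z_{2,\theta_2}z_{3,\theta_3}$ over the close triples in
$\D_N$, and over the triples in $\D_K$, $K\ge N$, that are not close but whose
parents are.

The close triples form the near part. For them (N) follows from \eqref{point},
\eqref{sigma}, and $\sum\prod_i\mu_i(\theta_i)^{1/2}\lesssim m_1m_2m_3$.

For the other triples we may assume by symmetry that $\theta_1\sim\theta_2$. The
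frequencies of $F$ lie in the cube of size $2K$ centered at
$\eta_{\theta_3}+(\eta_{\theta_1}-\eta_{\theta_2})$. Take $e$ good for
$\eta_{\theta_1}-\eta_{\theta_2}$. We apply Lemma \ref{LEM:lin}(iii) with the
deterministic envelope $A_{3,\theta_3}$ and with
$G=\|F\|_{L^2_{x'}}/A_{3,\theta_3}$, where $0/0=0$. By \eqref{point}, the
inequalities of Minkowski and H\"older, and \eqref{cross},
\[
\|G\|_{L^q(\Omega;L^2_{t,y})}\lesssim q^{\frac32}\|A_{1,\theta_1}A_{2,\theta_2}\|_{L^2_{t,y}}
\lesssim q^{\frac32}K^{-\frac12}\|A_{1,\theta_1}\|_*\|A_{2,\theta_2}\|_* .
\]
So the packet norm of $\I F$ is
$O(q^{3/2}\delta^{1/4}\prod_i\mu_i(\theta_i)^{1/2})$ in $L^q(\Omega)$. The sum over
the triples in $\D_K$ is at most a constant times
\[
q^{\frac32}\delta^{\frac14}m_3
\Big(\sum_{\theta_1\sim\theta_2\text{ in }\D_K}\mu_1(\theta_1)\mu_2(\theta_2)\Big)^{\frac12}.
\]
The sets $\theta_1\times\theta_2$ are disjoint, also for different $K$. Taking the
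$\ell^2$-norm in $K$ gives (F).

\medskip\noindent
{\bf Case (3):} two packets and one random factor.

Since the first and third arguments are symmetric, we may assume that the first
factor is a packet $v_1$, with center $\eta$. Let $v_l$ be the other packet, with
center $\eta'$, and let $z_i$ be the random factor. We decompose
\[
z_i=\sum_{\theta\in\D_N,\ \theta\approx\eta'}z_{i,\theta}
+\sum_{K\ge N}\ \sum_{\Theta\in\D_K,\ \Theta\sim\eta'}z_{i,\Theta}.
\]
The first sum has $O(1)$ terms. By \eqref{RdF}, its contribution satisfies (N).

Let $F_\Theta$ be the product with $z_i$ replaced by $z_{i,\Theta}$. Its
frequencies lie in the cube of size $4K$ centered at $\eta\pm(\eta_\Theta-\eta')$.
Take $e\in E$ good for $\eta_\Theta-\eta'$. Let $a(y-2t\eta\cdot e)$ be the
envelope \eqref{env} of $v_1$, and put $k_N(y)=N\jb{Ny}^{-2}$. The frequency
localization gives $|v_1|\lesssim|v_1|*_yk_N$. Hence
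\[
A(t,y)=C(a^2*k_N)^{\frac12}(y-2t\eta\cdot e)
\]
is also an envelope for $v_1$, and $\|A\|_*\lesssim\lambda_1$.

The weight $A^{-2}$ satisfies $A^{-2}(t,y)\lesssim\jb{N(y-y')}^2A^{-2}(t,y')$. It
is therefore comparable to $A^{-2}*_yN\chi(N\,\cdot)$, where $\chi\ge0$ is a fixed
nonzero Schwartz function with $\operatorname{supp}\widehat\chi\subset[-1,1]$.
Write $F_\Theta=\sum_\theta F_\theta$, summing over the cubes $\theta\in\D_N$
contained in $\Theta$. For the convolved weight, $F_\theta$ and $F_{\theta'}$ are
orthogonal unless $|\eta_\theta-\eta_{\theta'}|\lesssim N$. Consequently,
$G=\|F_\Theta\|_{L^2_{x'}}/A$ satisfies
\[
\|G\|_{L^2_{t,y}}^2\lesssim\sum_{\theta\subset\Theta}\iint A^{-2}|F_\theta|^2\,dx\,dt
\lesssim K^{-1}\lambda_l^2\sum_{\theta\subset\Theta}B_{i,\theta}^2 .
\]
In the last step we used H\"older's inequality in $x'$, and \eqref{cross} for the
envelopes of $v_l$ and $z_{i,\theta}$.

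By Lemma \ref{LEM:lin}(iii), the packet $\I F_\Theta$ has norm
$\lesssim\lambda_1\lambda_l(\sum_{\theta\subset\Theta}B_{i,\theta}^2)^{1/2}$. The
cubes $\Theta$ are disjoint, and there are $O(1)$ of them for each $K$. So the far
part has $Y$-norm $\lesssim\lambda_1\lambda_lB_i$, and (F) follows from
\eqref{exp} and \eqref{B}.

\medskip\noindent
{\bf Case (4):} one packet, with center $\eta$, and two random factors.

Let $1/r$ be the sum of the numbers $1/r_i$ of the two random factors.

\smallskip\noindent
{\bf $\bullet$ Subcase (4.a):} the product is $z_1\bar z_2v_3$.

This also covers $v_1\bar z_2z_3$. Apply the Whitney decomposition to
$z_1\bar z_2$. The sum over $\theta\approx\theta'$ in $\D_N$ has frequencies
$O(N)$. By Cauchy--Schwarz and \eqref{RdF}, its contribution satisfies (N).

For $K\ge N$, we sort the pairs $\theta\sim\theta'$ in $\D_K$ into $O(1)$ classes.
First fix $n=(\eta_\theta-\eta_{\theta'})/K$, and choose a coordinate vector $e$
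with $R<|n\cdot e|\le3R$. Then fix $\eta_{\theta'}\cdot e/K$ modulo $10R$. If
$(\theta,\theta')$ and $(\vartheta,\vartheta')$ lie in the same class, then
$|(\eta_\theta-\eta_{\vartheta'})\cdot e|\ge RK$.

Let $W=\sum z_{1,\theta}\bar z_{2,\theta'}$ be the sum over one class. The
frequencies of $Wv_3$ lie in the cube of size $2K$ centered at $\eta+Kn$. By
Lemma \ref{LEM:lin}(iii) with the envelope of $v_3$, the packet $\I(Wv_3)$ has norm
\[
\lesssim\lambda_3K^{\frac12}\|W\|_{L^2_{t,y}L^r_{x'}} .
\]
By \eqref{point} and Cauchy--Schwarz,
\[
\|W(t,x)\|_{L^q(\Omega)}\lesssim q\Big(\sum_\theta\sigma_{1,\theta}^2\Big)^{\frac12}
\Big(\sum_{\vartheta'}\sigma_{2,\vartheta'}^2\Big)^{\frac12}.
\]
Hence \eqref{cross} and \eqref{sigma} give
\begin{align*}
K\|W\|_{L^q(\Omega;L^2_{t,y}L^r_{x'})}^2
&\lesssim q^2K\sum_{\theta,\vartheta'}\|A_{1,\theta}A_{2,\vartheta'}\|_{L^2_{t,y}}^2\\
&\lesssim q^2\lambda_1^2\lambda_2^2\iint_{|(\xi-\xi')\cdot e|\ge K}
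\frac{K}{|(\xi-\xi')\cdot e|}\,d\mu_1(\xi)\,d\mu_2(\xi').
\end{align*}
For each of the four coordinate vectors, the sum of the last integral over dyadic
$K$ is at most $2m_1^2m_2^2$. This proves (F).

\smallskip\noindent
{\bf $\bullet$ Subcase (4.b):} the product is $z_1\bar v_2z_3$.

Let $\Pi$ be a smooth Fourier cutoff that equals $1$ for $|\xi-2\eta|\le2RN$ and
$0$ for $|\xi-2\eta|\ge4RN$. Its kernel is bounded in $L^1$, so $\Pi$ is bounded
on all the mixed Lebesgue spaces we use. The term $\bar v_2\,\Pi(z_1z_3)$ satisfies
(N). In $(1-\Pi)(z_1z_3)$ we apply the Whitney decomposition, and we write
$W=z_{1,\theta}z_{3,\theta'}$.

\smallskip\noindent
$\circ$ \underline{Subsubcase (4.b.i):} $\theta\approx\theta'$ in $\D_N$.

The $O(1)$ pairs with $|\eta_\theta-\eta|\le10RN$ satisfy (N), by \eqref{RdF}. For
the other pairs, $\Pi W=0$. The frequencies of $W\bar v_2$ lie in the cube of size
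$2N$ centered at $\eta_{\theta'}+(\eta_\theta-\eta)$. Take $e\in E$ good for
$\eta_\theta-\eta$. Apply Lemma \ref{LEM:lin}(iii) with $A$ the random envelope of
$z_{3,\theta'}$, and with $G$ the product of the envelopes of $z_{1,\theta}$ and
$v_2$. By \eqref{cross}, the resulting packet has norm
$\lesssim\lambda_2B_{1,\theta}B_{3,\theta'}$. The sum over all these pairs is
$\lesssim\lambda_2B_1B_3$. By \eqref{exp} and \eqref{B}, this satisfies (F).

\smallskip\noindent
$\circ$ \underline{Subsubcase (4.b.ii):} $\theta\sim\theta'$ in $\D_K$, $K\ge N$.

We first introduce random variables that do not depend on $\eta$. Let
\[
\gamma_{\theta\theta'}=K^{\frac12}\max_e\|W\|_{L^2_{t,y}L^r_{x'}},\qquad
\beta_K^2=\sum_{\theta\sim\theta',\ \vartheta\sim\vartheta'\text{ in }\D_K}
\frac{\gamma_{\theta\theta'}\gamma_{\vartheta\vartheta'}}
{\jb{(\eta_\theta-\eta_\vartheta)/K}^{1/2}},
\]
where the maximum is over the $e\in E$ that are good for
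$\eta_\theta-\eta_{\theta'}$. By \eqref{point}, \eqref{sigma}, and \eqref{cross},
\[
\|\gamma_{\theta\theta'}\|_{L^q(\Omega)}\lesssim
q\lambda_1\lambda_3\big(\mu_1(\theta)\mu_3(\theta')\big)^{\frac12}.
\]
We bound $(\mu_1(\theta)\mu_3(\theta')\mu_1(\vartheta)\mu_3(\vartheta'))^{1/2}$ by
\[
\begin{cases}
\mu_1(\theta)\mu_3(\theta')+\mu_1(\vartheta)\mu_3(\vartheta')
&\text{if }|\eta_\theta-\eta_\vartheta|\le100RK,\\
\mu_1(\theta)\mu_3(\vartheta')+\mu_1(\vartheta)\mu_3(\theta')&\text{otherwise}.
\end{cases}
\]
In each of these products the two cubes are at distance at least $K$, and this
distance is comparable to $K\jb{(\eta_\theta-\eta_\vartheta)/K}$. Each pair of
cubes occurs $O(1)$ times. Therefore
\begin{equation}\label{beta}
\begin{split}
\Big\|\sum_K\beta_K^2\Big\|_{L^{q/2}(\Omega)}
&\lesssim q^2\lambda_1^2\lambda_3^2\sum_K\iint_{|\xi-\xi'|\ge K}
\Big(\frac K{|\xi-\xi'|}\Big)^{\frac12}d\mu_1(\xi)\,d\mu_3(\xi')\\
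&\lesssim q^2\lambda_1^2\lambda_3^2m_1^2m_3^2 .
\end{split}
\end{equation}
To obtain (F), it now suffices to bound the $Y$-norm of the remaining terms by
$C\lambda_2\|\beta\|_{\ell^2}$. Put $d_{\theta\theta'}=\eta_\theta+\eta_{\theta'}-2\eta$.

Suppose first that $|d_{\theta\theta'}|\ge RK$. The frequencies of
$\bar v_2(1-\Pi)W$ lie in the cube of size $2K$ centered at
$\eta+d_{\theta\theta'}$. Take $e\in E$ good for both $d_{\theta\theta'}$ and
$\eta_\theta-\eta_{\theta'}$. Lemma \ref{LEM:lin}(iii), with the envelope of $v_2$,
gives a packet of norm
\[
\lesssim\lambda_2\big(K/|d_{\theta\theta'}|\big)^{\frac12}\gamma_{\theta\theta'} .
\]
For any two such pairs in $\D_K$, the triangle inequality gives
\[
\jb{(\eta_\theta-\eta_\vartheta)/K}\lesssim
|d_{\theta\theta'}|\,|d_{\vartheta\vartheta'}|/K^2 .
\]
Squaring the sum of the packet norms at level $K$, we see that this sum is
$\lesssim\lambda_2\beta_K$, as required.

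Suppose finally that $|d_{\theta\theta'}|<RK$. There are $O(1)$ such pairs for each
$K$, and the frequencies of $(1-\Pi)W$ satisfy $2RN\le|\xi-2\eta|\le2RK$. Use a
smooth partition of unity to split $(1-\Pi)W$ into $O(1)$ pieces for each dyadic
$M\in[N,K]$. Each piece has frequencies in a cube of size $M$ centered at
$2\eta+d$, with $|d|\ge RM$, and the multipliers have kernels bounded in $L^1$.
Take $e\in E$ good for both $d$ and $\eta_\theta-\eta_{\theta'}$. By
Lemma \ref{LEM:lin}(iii), with the envelope of $v_2$, the piece produces a packet
of size $2M$ and norm
\[
\lesssim\lambda_2(M/K)^{\frac12}\gamma_{\theta\theta'}\le\lambda_2(M/K)^{\frac12}\beta_K .
\]
By Young's inequality,
$\|\sum_{K\ge M}(M/K)^{1/2}\beta_K\|_{\ell^2_M}\lesssim\|\beta\|_{\ell^2}$.
Together with \eqref{beta}, this proves (F) and completes the proof.
\end{proof}

\section{Almost sure scattering}

In this section the equation is defocusing. We use two deterministic results.

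\begin{lemma}\label{LEM:RV}
\textup{(i) (\cite{RV})} If $\|\nabla U_0\|_{L^2}\le E_0$, then \eqref{NLS} has a
global solution $U\in C(\R;\dot H^1)$ with data $U_0$ and $\|U\|_6\le C_1(E_0)$.
If $U_0\in H^2$, persistence of regularity gives
$\|\jb{\nabla}^2(|U|^2U)\|_{3/2}\le C(\|U_0\|_{H^2})$.

\textup{(ii) (\cite{TV})} Given $E_0,\Lambda>0$, there is $\eps>0$ with the
following property. Let $W\in C(I;\dot H^1)$ solve
$i\partial_tW+\Delta W=|W|^2W+F$ on a compact interval $I$, with
\[
\|\nabla W\|_{L^\infty_tL^2_x}\le E_0,\qquad\|W\|_6\le\Lambda,\qquad
\|\nabla F\|_{L^1_tL^2_x}\le\eps .
\]
If $U$ is the solution from \textup{(i)} that agrees with $W$ at some time in $I$,
then $\|U-W\|_{L^6(I\times\R^4)}\le1$.
\end{lemma}

We first show that smooth solutions are stable under small rough perturbations.

\begin{lemma}\label{LEM:stab}
For each $\Lambda>0$ there is $\eps(\Lambda)>0$ with the following property. If
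$\|U_0\|_{H^2}\le\Lambda$, and if $z=S(t)z_0\in L^6$ satisfies
$\ZZ(z,[0,\infty))\le\eps(\Lambda)$, then \eqref{NLS} has a solution on
$[0,\infty)$ with data $U_0+z_0$.
\end{lemma}

\begin{proof}
Let $U$ be the solution with data $U_0$, and let $U=\sum_{M\ge1}U_M$ be a smooth
Littlewood--Paley decomposition. By Lemmas \ref{LEM:lin} and \ref{LEM:RV}(i), each
$U_M$ is a packet of size $M$ and norm at most $C(\Lambda)M^{-1}$. In particular,
$U\in Y$. Define the real-linear operator
\[
\mathcal L_Jv=-i\big(2\N_J(U,U,v)+\N_J(U,v,U)\big).
\]
We can split $[0,\infty)$ into $n\le n(\Lambda)$ consecutive intervals $J_k$ on
which $\|[U_M]_{M,J_k}\|_{\ell^2_M}$ is smaller than any prescribed absolute
constant. Indeed, large $M$ contribute little, and the remaining $M$ involve
finitely many $L^p$-norms with $p<\infty$. By Proposition \ref{PROP}(i), we may
thus assume that $\|\mathcal L_{J_k}\|_{Y\to Y}\le\frac12$.

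If $k<l$, then $\mathcal L_{J_l}v$ vanishes on $J_k$, so
$\mathcal L_{J_k}\mathcal L_{J_l}=0$. Hence
\[
1-\mathcal L_{[0,\infty)}=(1-\mathcal L_{J_1})\cdots(1-\mathcal L_{J_n}),
\]
and this operator has an inverse on $Y$ of norm at most $2^n$.

The function $U+z+v$ is a solution if $(1-\mathcal L_{[0,\infty)})v=\mathcal R(v)$,
where $\mathcal R$ collects the terms that contain $z$ or are at least quadratic in
$v$. On the ball of radius $\rho\le1$ in $Y$, the map $\mathcal R$ is bounded by
$C(\Lambda)(\eps+\rho^2)$ and has Lipschitz constant at most
$C(\Lambda)(\eps+\rho)$. We choose $\rho$ and then $\eps$ small, and apply the
contraction principle.
\end{proof}

For data of finite variance, a local solution is automatically global.

\begin{lemma}\label{LEM:pc}
Suppose that $\jb{x}u_0\in L^2$ and that \eqref{NLS} has a solution $u$ on $[0,T]$
for some $T>0$. Then $u$ extends to a solution on $[0,\infty)$.
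\end{lemma}

\begin{proof}
Put $h=e^{-i|x|^2/4T}u(T)\in L^2$. The boost of $u$ by $\eta$ has data
$e^{i\eta\cdot x}u_0$, and at time $T$ it equals $e^{i|x|^2/4T}h(x-2T\eta)$. By
\eqref{Lip},
\[
\|h(\cdot-2T\eta)-h\|_{L^2}\le C(\|u\|_6)\,|\eta|\,\|xu_0\|_{L^2}.
\]
Hence $h\in H^1$.

For $t\ge T$ we use the pseudo-conformal transformation
\[
u(t,x)=t^{-2}e^{i|x|^2/4t}\,\bar w(\tau,x/t),\qquad\tau=1/t .
\]
It turns \eqref{NLS} into $i\partial_\tau w+\Delta w=\tau^2|w|^2w$, with $H^1$ data
at $\tau=1/T$. The usual critical local theory \cite{CW} is unaffected by the
smooth bounded coefficient. It gives a maximal $H^1$ solution on an interval
$(\tau_*,1/T]$ with $\tau_*\ge0$, whose $L^6$-norm is infinite if $\tau_*>0$. Since
\[
\frac d{d\tau}\Big(\frac12\|\nabla w\|_{L^2}^2+\frac{\tau^2}4\|w\|_{L^4}^4\Big)
=\frac\tau2\|w\|_{L^4}^4\ge0,
\]
the norm $\|\nabla w(\tau)\|_{L^2}$ is bounded on $(\tau_*,1/T]$.

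The function $W=\tau w$ solves $i\partial_\tau W+\Delta W=|W|^2W+iw$, and
$\|\nabla W(\tau)\|_{L^2}\le E_0$ for some $E_0$. On an interval $I$, the error
satisfies $\|\nabla w\|_{L^1_\tau L^2_x}\lesssim|I|$. Apply Lemma \ref{LEM:RV} with
$\Lambda=C_1(E_0)+2$. On every compact $I\subset(\tau_*,1/T]$ shorter than a fixed
length, the bound $\|W\|_{L^6(I\times\R^4)}\le\Lambda$ improves to $\Lambda-1$. By
continuity, it holds on all such intervals.

Therefore $W\in L^6((\tau_*,1/T]\times\R^4)$, and so $\tau_*=0$. A change of
variables shows that the $L^6$-norm of $u$ on $[T,\infty)$ equals that of $W$ on
$(0,1/T]$. This gives the required extension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:3}]
By Lemma \ref{LEM:L2}, it is enough to find a solution in $L^6(\R\times\R^4)$.

(a) Let $\mathcal O_n$ be the interior of the set of $\phi\in H^\alpha$ for which
such a solution exists on an event of probability at least $1-\frac1n$. We claim
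that $\mathcal O_n$ contains every $\phi_0\in L^2$ with compact Fourier support.

Choose $\Lambda$ so that $P(\|\phi_0^\omega\|_{H^2}>\Lambda)\le\frac1{2n}$. Given
$\phi\in H^\alpha$, put $z=S(t)(\phi-\phi_0)^\omega$. By Proposition \ref{PROP}(ii)
and \eqref{fphi},
\[
P\big(\ZZ(z,[0,\infty))>\eps(\Lambda)\big)\le\frac1{4n}
\]
once $\|\phi-\phi_0\|_{H^\alpha}$ is small enough. The same holds for negative
times. Lemma \ref{LEM:stab}, with $U_0=\phi_0^\omega$, proves the claim.

Thus each $\mathcal O_n$ is open and dense. By Baire's theorem,
$\mathcal G=\bigcap_n\mathcal O_n$ is a dense $G_\delta$ set. For
$\phi\in\mathcal G$, the global solution exists almost surely.

(b) By \eqref{K}, Plancherel's theorem, and the bounds on $\psi_j$,
\[
\mathbb E\|x\phi^\omega\|_{L^2}^2\lesssim\sum_j\|\nabla(\psi_j\widehat\phi\,)\|_{L^2}^2
\lesssim\|\jb{x}\phi\|_{L^2}^2 .
\]
So $\jb{x}\phi^\omega\in L^2$ almost surely. Theorem \ref{THM:2}(i) provides a local
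solution, and Lemma \ref{LEM:pc} extends it in both time directions.
\end{proof}

\end{document}
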